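\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\U}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\Y}{\mathcal Y}
\newcommand{\sP}{\mathsf P}
\newcommand{\sF}{\mathsf F}
\newcommand{\En}{\mathscr E}
\newcommand{\OP}{\mathrm{OP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\title{Large time existence for gravity water waves over large topography\\ and Dirichlet--Neumann Sobolev spaces}
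\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how long an irrotational gravity wave of amplitude $\eps$ stays smooth when it travels over a bottom whose variations are comparable to the depth. For a flat bottom, existence on the time scale $1/\eps$, uniformly in the shallowness parameter, is well known. For a large topography, the known uniform time was of order one unless surface tension was added.

We reach the time $1/\eps$ without surface tension, for every smooth bottom of positive depth and in every dimension. The bounds are uniform in the shallowness parameter and lose no derivatives. As a consequence, the Saint-Venant equations are justified on the same time scale. The proof measures regularity by a polynomial in the Dirichlet--Neumann operator of the fluid at rest, which commutes with the linear flow and remains elliptic of order two in the shallow water limit.
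\end{abstract}

\section{Introduction}

At the end of the 18th century Lagrange found that long waves on water of depth $h$ travel at a speed proportional to $\sqrt h$. A variable bottom therefore acts on them as a variable propagation speed. The nonlinear equations for long waves were written down by Saint-Venant in 1871. To relate them to the exact equations of motion, one needs solutions of the latter which live long enough for nonlinear effects to develop, however shallow the water is.

We use the formulation of Zakharov \cite{Z} and of Craig and Sulem \cite{CS}, in the dimensionless form of \cite{Lbook}. The fluid occupies the region $-h(x)<z<\eta(t,x)$, where $x\in\R^d$, $d\ge1$. Throughout we assume
\begin{equation}\label{bottom}
h\in C_b^\infty(\R^d),\qquad \inf h>0,
\end{equation}
where $C_b^\infty$ consists of the smooth functions which are bounded with all their derivatives. The ratio of the typical depth to the horizontal scale is $\delta\in(0,1]$, and $\mu=\delta^2$ is called the \emph{shallowness parameter}.

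\begin{definition}[Dirichlet--Neumann operator]
Given $\psi$ on $\R^d$, let $\phi$ minimise $\int(|\nabla\phi|^2+\delta^{-2}|\partial_z\phi|^2)\,dx\,dz$ over the fluid region, subject to $\phi|_{z=\eta}=\psi$. We set
\[
\G\psi=\G[\eta]\psi:=\big(\delta^{-2}\partial_z\phi-\nabla\eta\cdot\nabla\phi\big)\big|_{z=\eta},\qquad \G_0:=\G[0].
\]
\end{definition}

The gravity water waves equations are
\begin{equation}\label{WW}
\left\{\begin{aligned}
&\partial_t\eta=\G\psi,\\
&\partial_t\psi+\eta+\frac12|\nabla\psi|^2-\frac{\delta^2(\G\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+\delta^2|\nabla\eta|^2)}=0.
\end{aligned}\right.
\end{equation}
Two more parameters are implicit here: the size $\eps$ of the initial data, and the size $\beta$ of $h-1$. The topography is called \emph{large} when $\beta$ is of order one.

\subsection{The large time problem}

For fixed parameters the local theory is well developed. We mention Yosihara \cite{Y} for nearly flat configurations, Wu \cite{W1,W2} for infinite depth, Lannes \cite{L05} for smooth bottoms, and Alazard, Burq and Zuily \cite{ABZ} for general bottoms. The shallow water limit was first treated for analytic data, see Kano and Nishida \cite{KN}.

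In 2008 Alvarez-Samaniego and Lannes \cite{AL} obtained Sobolev bounds which are uniform in $\mu$; see also Iguchi \cite{I}. In the form given in \cite[Chapter 4]{Lbook}, the existence time is of order $1/\max(\eps,\beta)$. Over a large topography this time does not grow as the amplitude tends to zero.

In 2010 Bresch and M\'etivier \cite{BM} reached the time $1/\eps$ over a large topography for the Saint-Venant equations. In 2017 M\'esognon-Gireau \cite{M} did so for water waves with a surface tension whose size is tied to $\mu$. His proof estimates time derivatives and then recovers space derivatives from the equations, and the surface tension is needed to close this argument. For pure gravity waves the following question remained.
\begin{quote}
\emph{Over a large topography, do solutions of \eqref{WW} of size $\eps$ exist, and remain of size $\eps$, for times of order $1/\eps$, uniformly in $\mu$?}
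\end{quote}
It is discussed in \cite[Section 2.5]{D} and recorded as open in the introduction of \cite{F}. We are not aware of a later solution.

\medskip
\noindent\textbf{Original work.}\\
Theorem \ref{main} answers the question in the affirmative for every bottom satisfying \eqref{bottom}. The bottom need not be close to a constant or have a limit at infinity, and it may trap waves. The data need no preparation. Corollary \ref{SV} shows that the Saint-Venant equations approximate \eqref{WW} with relative error $O(\mu t)$ on the whole time interval.

\subsection{Sobolev spaces adapted to an operator}

The restriction on $\beta$ comes from differentiating the equations. The commutator $[\partial_x^\alpha,\G_0]$ has size $\beta$, and it contributes to the growth of the energy even when $\eps=0$.

We take our starting point from Taranto's thesis \cite[Chapter 3]{T} and the related work of Ruzhansky and Taranto \cite{RT}. They study $\partial_t^2u+a(t)\mathcal Lu=0$ for a hypoelliptic operator $\mathcal L$, and they measure regularity by functions of $\mathcal L$ itself. These commute with the equation, so for positive Lipschitz $a$ the energy grows only through $\partial_ta$. The resulting spaces are compared with the Euclidean ones afterwards. For a sub-Laplacian on a group of step two, the space of order $s$ lies locally between $H^s$ and $H^{s/2}$. Adapted operators also have a history in fluid mechanics. They are used for singular limits by M\'etivier and Schochet \cite{MS} and in \cite{BM}, and powers of the Dirichlet--Neumann operator appear in the local energies of Shatah and Zeng \cite{SZ}.

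\medskip
\noindent\textbf{Original work.}\\
The operator $\G_0$ has order two at frequencies below $1/\delta$ and order one above. Uniformly in $\delta$, its Sobolev spaces therefore show the same gap between $H^s$ and $H^{s/2}$. We close the gap by using
\begin{equation}\label{defR}
\cR:=(1+\G_0)(1+\delta^2\G_0).
\end{equation}
We prove that $\cR$ is an invertible pseudo-differential operator of order two, uniformly in $\delta$. We then show that its powers can be passed through the nonlinear equations with errors which are quadratic and lose no derivatives. For this step we use Alinhac's good unknown \cite{A}, in a form close to that of \cite{ABZ}, and a regularising change of variables as in \cite{L05}.

\subsection{Overview}

Section \ref{S2} fixes the function spaces and states the results that we quote. Section \ref{S3} studies the Dirichlet--Neumann operator and the spaces defined by $\cR$. Section \ref{S4} contains the main results and their proofs, and Section \ref{S5} lists some remaining questions.

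\medskip
\noindent\textbf{Index of notation}

\smallskip
\noindent\begin{tabular}{@{}p{3.3cm}p{11.5cm}@{}}
$N=2n$ & a fixed even integer with $N>d+6$\\
$\nabla$, $D$, $\jb\xi$ & gradient in $x$, $-i\nabla$, $(1+|\xi|^2)^{1/2}$\\
$S$, $\nabla_\delta$ & the strip $\R^d_x\times(-1,0)_r$, the gradient $(\nabla,\delta^{-1}\partial_r)$\\
$Y=(Y',Y_{d+1})$ & horizontal and vertical parts of a vector\\
$(\cdot,\cdot)$ & inner product of $L^2(\R^d)$ or $L^2(S)$\\
$L$, $L_j$ & $(-\Delta)^n$ and $-\partial_j(-\Delta)^{n-1}$, so that $L=\sum_jL_j\partial_j$\\
$[A;f,g]$ & $A(fg)-fAg-gAf$\\
$\lesssim$, $\sim$, $O(\cdot)$ & bounds whose constants may depend on $d$, $N$, $h$ and the Sobolev indices, but not on $\delta$ or on the unknowns
\end{tabular}

\section{Preliminaries}\label{S2}

In this Section we collect the background material: product rules, pseudo-differential operators, and the basic properties of \eqref{WW}.

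\subsection{Sobolev spaces with a parameter}

\begin{definition}[The spaces $H^{s,\tau}$]
For $s,\tau\in\R$, the space $H^{s,\tau}$ has the norm
\[
|f|_{s,\tau}:=\|\jb D^s\jb{\delta D}^\tau f\|_{L^2(\R^d)}.
\]
For functions on $S$, we write $\|\cdot\|_{s,\tau}$ for the norm of $L^2((-1,0);H^{s,\tau})$. The index $\tau$ is omitted when it is zero.
\end{definition}

Since $\delta\jb\xi\le\jb{\delta\xi}\le\jb\xi$, we have
\begin{equation}\label{trade}
\delta|f|_{s+1,\tau-1}\le|f|_{s,\tau}\le|f|_{s+1,\tau-1}.
\end{equation}

\begin{lemma}\label{prod}
\begin{enumerate}
\item[(i)] If a linear operator maps $H^\sigma$ to $H^{\sigma+m}$ with norm at most $M$ for $\sigma=s$ and $\sigma=s+\tau$, then it maps $H^{s,\tau}$ to $H^{s+m,\tau}$ with norm $O(M)$. In particular,
\begin{align*}
|fg|_{s,\tau}&\lesssim|f|_{W^{1,\infty}}|g|_{s,\tau}&&\text{if }|s|,|s+\tau|\le1,\\
|fg|_{s,\tau}&\lesssim|f|_{N-1}|g|_{s,\tau}&&\text{if }|s|,|s+\tau|\le N-1.
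\end{align*}
\item[(ii)] For $s\ge1$ we have $|fg|_{s,-1/2}\lesssim|f|_{N-2}|g|_{s,-1/2}+|f|_{s,-1/2}|g|_{N-2}$.
\item[(iii)] For $|\gamma|\le n$ we have $|\partial^\gamma f|_{W^{1,\infty}}\lesssim|f|_{N-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\jb{\delta\xi}\sim1+\delta\jb\xi$. Hence $|f|_{s,\tau}\sim|f|_s+\delta^\tau|f|_{s+\tau}$ if $\tau\ge0$, while $|f|_{s,\tau}\sim\inf_{f=f_1+f_2}(|f_1|_s+\delta^\tau|f_2|_{s+\tau})$ if $\tau<0$. This proves (i).

The weight $w(\xi)=\jb\xi^s\jb{\delta\xi}^{-1/2}$ is non-decreasing in $|\xi|$ and doubling, so $w(\xi)\lesssim w(\xi-\xi')+w(\xi')$. Young's inequality and $\|\widehat f\|_{L^1}\lesssim|f|_{N-2}$ give (ii). Part (iii) is the Sobolev embedding, since $n-3>d/2$.
\end{proof}

\begin{remark}\label{leib}
In a product $\partial^\gamma f\,\partial^{\gamma'}g$ with $|\gamma|+|\gamma'|\le N+1$, one factor carries at most $n$ derivatives. We always estimate such a product by treating that factor as a Lipschitz multiplier, using (i) and (iii).
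\end{remark}

By (ii), $H^{N,-1/2}$ and $H^{N-1,-1/2}$ are algebras, uniformly in $\delta$. So is the space $\Y$ of functions on $S$ with norm
\[
\|f\|_\Y:=\|f\|_{N,-1/2}+\sup_r|f(\cdot,r)|_{N-1}.
\]

\subsection{Pseudo-differential operators}

\begin{definition}[The classes $\OP^{m,\ell}$]
A family $p_\delta(x,D)$ belongs to $\OP^{m,\ell}$ if
\[
\|\partial_x^\gamma\partial_\xi^\alpha p_\delta(x,\xi)\|\le C_{\alpha\gamma}\jb\xi^{m-|\alpha|}\jb{\delta\xi}^{\ell}\qquad\text{for all }\alpha,\gamma,
\]
with constants independent of $\delta$. The symbol may take values in the bounded operators between two Hilbert spaces.
\end{definition}

Our Hilbert spaces will be powers of $\mathbb C$ and of $L^2(-1,0)$. We use three standard facts, in which all bounds are uniform in $\delta$.

\begin{enumerate}
\item[(P1)] An operator in $\OP^{m,\ell}$ maps $H^{s,\tau}$ to $H^{s-m,\tau-\ell}$. Adjoints stay in the same class, and orders add under composition. The commutator of scalar operators in $\OP^{m,\ell}$ and $\OP^{m',\ell'}$ lies in $\OP^{m+m'-1,\ell+\ell'}$. This is the calculus of \cite[Sections 18.4--18.6]{H} for the metric $dx^2+\jb\xi^{-2}d\xi^2$, for which our weights are uniformly admissible.

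\item[(P2)] If $A\in\OP^{0,0}$ has a uniformly bounded inverse on $L^2$, then $A^{-1}\in\OP^{0,0}$. This is due to Beals \cite{B}. His criterion says that an operator lies in $\OP^{0,0}$ exactly when its iterated commutators with derivatives and with $k$ coordinate functions map $H^s$ to $H^{s+k}$. The criterion extends to operator-valued symbols by taking matrix coefficients, and it passes to inverses through $[X,A^{-1}]=-A^{-1}[X,A]A^{-1}$.

\item[(P3)] If $Q\in\OP^{0,0}$ is scalar, then $|[Q,f]g|_{s+1}\lesssim|f|_{W^{1,\infty}}|g|_s$ for $-1\le s\le0$. This is the commutator estimate of Calder\'on and Coifman--Meyer, see \cite[Section 3.6]{Tay}. By Lemma \ref{prod}(i) it also holds from $H^{0,-1/2}$ to $H^{1,-1/2}$.
\end{enumerate}

Writing $[Q,V\cdot\nabla]=[Q,V]\cdot\nabla+V\cdot[Q,\nabla]$, we obtain for such $Q$ that
\begin{equation}\label{QV}
[Q,V\cdot\nabla]\ \text{ has norm }O(|V|_{W^{1,\infty}})\text{ on }L^2\text{ and on }H^{1,-1/2}.
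\end{equation}

\subsection{The water waves equations}

The velocity at the surface, $(V,W)=(\nabla\phi,\delta^{-1}\partial_z\phi)|_{z=\eta}$, is given by
\begin{equation}\label{VW}
V=\nabla\psi-\delta W\nabla\eta,\qquad W=\delta\,\frac{\G\psi+\nabla\eta\cdot\nabla\psi}{1+\delta^2|\nabla\eta|^2}=\delta(\G\psi+V\cdot\nabla\eta).
\end{equation}
The derivative of $\G[\eta]$ with respect to $\eta$ is given by Lannes' formula \cite{L05}, \cite[Chapter 3]{Lbook}:
\begin{equation}\label{shape}
d\G(\dot\eta)\psi=-\G(\delta W\dot\eta)-\dv(V\dot\eta).
\end{equation}
For a solution of \eqref{WW} we put
\[
D_t:=\partial_t+V\cdot\nabla,\qquad q:=\eta+\tfrac12(|V|^2+W^2),\qquad a:=1+\delta D_tW.
\]
The function $a$ is the \emph{Taylor coefficient}. The two equations in \eqref{WW}, and the gradient of the second, take the form
\begin{equation}\label{ident}
\delta D_t\eta=W,\qquad\partial_t\psi-\delta W\partial_t\eta=-q,\qquad D_tV+a\nabla\eta=0.
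\end{equation}
From \eqref{VW}--\eqref{ident} we get
\begin{equation}\label{Wt}
\partial_t(\G\psi)=-\G q-\dv(V\G\psi),\qquad
\partial_tW=\delta\big(-\G q-\G\psi\,\dv V+\partial_tV\cdot\nabla\eta\big).
\end{equation}
Eliminating $\partial_tV$ expresses $a$ in terms of $(\eta,\psi)$ at a fixed time:
\begin{equation}\label{aform}
(1+\delta^2|\nabla\eta|^2)\,a=1+\delta V\cdot\nabla W-\delta^2\big(\G q+\G\psi\,\dv V+(V\cdot\nabla V)\cdot\nabla\eta\big).
\end{equation}
We also recall that $|\eta|_0^2+(\psi,\G\psi)$, which is twice the Hamiltonian, is conserved. Finally, we need local existence for fixed $\delta$.

\begin{theorem}[Alazard--Burq--Zuily \cite{ABZ}]\label{local}
Let $(\eta_0,\psi_0)\in H^N\times H^N$ satisfy $(V_0,W_0)\in H^{N-1/2}$, $h+\eta_0\ge c_0$ and $a|_{t=0}\ge c_0$ for some $c_0>0$. Then \eqref{WW} has a unique solution on some interval $[-T,T]$ with $(\eta,\psi)$ continuous in $H^N\times H^N$ and $(V,W)$ continuous in $H^{N-1/2}$. The time $T$ is bounded below in terms of $\delta$, $h$, $c_0$ and these norms of the data.
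\end{theorem}

\section{Dirichlet--Neumann Sobolev spaces}\label{S3}

In this Section time is frozen. We assume $|\eta|_N\le\eps_*$, where $\eps_*>0$ is a sufficiently small constant depending only on $d$, $N$ and $h$. We compare each object with its value at $\eta=0$, for the same bottom.

\subsection{The harmonic extension}

Let $E:=e^{r(\jb{\delta D}-1)}$, which extends functions from $r=0$ to $S$. We have $\int_{-1}^0|r|^{2k}e^{2r(\lambda-1)}dr\lesssim\lambda^{-2k-1}$ for $\lambda\ge1$, and $\delta^{-1}(\jb{\delta\xi}-1)=\delta|\xi|^2/(\jb{\delta\xi}+1)$. It follows that
\begin{equation}\label{ext}
E\in\OP^{0,-1/2},\qquad\nabla_\delta E=E'\nabla\quad\text{with }E'\in\OP^{0,-1/2}.
\end{equation}
We map $S$ onto the fluid region by $z=\Sigma(x,r):=rh+(1+r)E\eta$. The vector $\kappa:=(\delta\nabla,\partial_r)\big((1+r)E\eta\big)$ satisfies $\|\kappa\|_\Y\lesssim|\eta|_N$. In particular $\partial_r\Sigma=h+\kappa_{d+1}\ge h/2$. The Dirichlet integral becomes $(\sP\nabla_\delta\Phi,\nabla_\delta\Phi)$, where
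\[
\sP=\begin{pmatrix}\partial_r\Sigma\,I_d&-\delta\nabla\Sigma\\-\delta\nabla\Sigma^{T}&(1+\delta^2|\nabla\Sigma|^2)/\partial_r\Sigma\end{pmatrix}=\sP_0(x,r)+\sF(x,r,\kappa).
\]
Here $\sP_0\in C_b^\infty$ is the value at $\eta=0$. Both $\sP$ and $\sP_0$ are uniformly bounded and positive definite.

The entries of $\sF$ are polynomials without constant term in $\kappa$ and $(h+\kappa_{d+1})^{-1}-h^{-1}$, with coefficients in $C_b^\infty$. Since $\Y$ is an algebra, $\sF$ and its partial derivatives, evaluated at $\kappa$, satisfy
\begin{equation}\label{F}
\|\sF\|_\Y+\|\sF_{x_j}\|_\Y+\|\sF_\kappa-\sF_\kappa|_{\kappa=0}\|_\Y\lesssim|\eta|_N,\qquad\sF_\kappa|_{\kappa=0}\in C_b^\infty.
\end{equation}

Let $\cH f$ be the minimiser on $S$ with trace $f$ at $r=0$, and let $\U:=\nabla_\delta\cH$. We write $\cH_0$, $\U_0$ when $\eta=0$. Green's formula reads
\begin{equation}\label{green}
(\G f,\chi|_{r=0})=(\sP\,\U f,\nabla_\delta\chi)\qquad\text{for all }\chi\in H^1(S).
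\end{equation}
Thus $\G=(\nabla_\delta E)^*\sP\,\U=\U^*\sP\,\U$. When $\sP$ is the identity, $\G$ has symbol $\delta^{-1}|\xi|\tanh(\delta|\xi|)$. Comparing the two minimisation problems gives
\begin{equation}\label{coer}
(f,\G f)\sim|\nabla f|_{0,-1/2}^2.
\end{equation}

\begin{proposition}\label{ell}
We have $\G_0\in\OP^{2,-1}$. If $|s|,|s+\tau|\le N-1$, then
\begin{align}
\|\U f\|_{s,\tau}+|\G f|_{s-1,\tau+1/2}&\lesssim|\nabla f|_{s,\tau-1/2},\label{e1}\\
\|\cH f\|_{s+1,\tau}&\lesssim|f|_{s+1,\tau-1/2}.\label{e2}
\end{align}
For $\eta=0$ these bounds hold for all $s,\tau$. Moreover,
\begin{equation}\label{e3}
\|\U f\|_\Y+|\G f|_{N-1}\lesssim|\nabla f|_{N,-1}.
\end{equation}
The differences $\U-\U_0$, $\G-\G_0$, $\cH-\cH_0$ satisfy \eqref{e1}--\eqref{e3} with an additional factor $|\eta|_N$ on the right.
\end{proposition}

\begin{proof}
\emph{The fluid at rest.} Let $\mathcal V$ be the space of fields $\nabla_\delta\chi$ with $\chi\in H^1(S)$ and $\chi|_{r=0}=0$. For $X\in L^2(S)^{d+1}$, let $\Gamma X$ be the unique element of $\mathcal V$ such that $\sP_0\Gamma X+X$ is orthogonal to $\mathcal V$.

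The functions $\sqrt2\sin(kr)$, $k\in\pi(\mathbb N_0+\frac12)$, form an orthonormal basis of $L^2(-1,0)$, and so do the functions $\sqrt2\cos(kr)$. Define a Fourier multiplier $\mathsf T$ by
\[
\mathsf T(\xi)\sin(kr):=\frac{\big(i\xi\sin(kr),\ \delta^{-1}k\cos(kr)\big)}{(|\xi|^2+\delta^{-2}k^2)^{1/2}}.
\]
It is an isometry from $L^2(S)$ onto $\mathcal V$. Its coefficients are homogeneous of degree zero in $(\xi,k/\delta)$, and $k/\delta\ge1$, so $\mathsf T\in\OP^{0,0}$. Since $\mathsf T^*\sP_0\mathsf T$ is uniformly positive, (P1) and (P2) give
\[
\Gamma=-\mathsf T(\mathsf T^*\sP_0\mathsf T)^{-1}\mathsf T^*\in\OP^{0,0}.
\]
By \eqref{green} we have $\U_0=(1+\Gamma\sP_0)\nabla_\delta E$. With \eqref{ext}, this proves that $\G_0\in\OP^{2,-1}$ and that \eqref{e1} holds at $\eta=0$.

Next we show that $\Gamma$ is bounded on $\Y$. Let $X\in\Y$, $Y=\Gamma X$ and $J=\sP_0Y+X$. We know that $\|(Y,J)\|_{N,-1/2}\lesssim\|X\|_\Y$. As $Y\in\mathcal V$ and $J\perp\mathcal V$,
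\[
\partial_rY'=\delta\nabla Y_{d+1},\qquad\partial_rJ_{d+1}=-\delta\dv J'.
\]
We apply the trace inequality
\[
\sup_r|g|_{N-1}^2\le\|g\|_{N-1}^2+2\|g\|_{N-1,1/2}\|\partial_rg\|_{N-1,-1/2}
\]
to $g=Y'$ and $g=J_{d+1}$. By \eqref{trade}, both have norm $O(\|X\|_\Y)$ in $\Y$. Solving the last row of $J=\sP_0Y+X$ gives the same bound for $Y_{d+1}$. Since $\|\nabla_\delta Ef\|_\Y\lesssim|\nabla f|_{N,-1}$, the bound \eqref{e3} for $\U_0$ follows.

\emph{The general case.} By \eqref{green} we have $\U=\U_0+\Gamma\sF\,\U$. By \eqref{F} and Lemma \ref{prod}, the operator $\Gamma\sF$ has norm $O(|\eta|_N)$ on $\Y$, and also for $\|\cdot\|_{s,\tau}$ in the stated range. The Neumann series gives all the bounds on $\U$ and $\U-\U_0$. Those on $\G$ and $\G-\G_0$ follow from $\G=(\nabla_\delta E)^*\sP\,\U$.

Finally, $\|\chi\|_{s+1,\tau}\lesssim\|\nabla_\delta\chi\|_{s,\tau}$ whenever $\chi|_{r=0}=0$. Applying this to $\cH f-Ef$ and to $\cH f-\cH_0f$ gives the bounds on $\cH$ and $\cH-\cH_0$.
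\end{proof}

The Neumann series also shows that $\U$ depends smoothly on $\eta$. A variation of $\U f$ lies in $\mathcal V$, and is therefore orthogonal to the range of $\sP\,\U$. Differentiating $\G=\U^*\sP\,\U$, we obtain
\begin{equation}\label{dG}
d\G(\dot\eta)=\U^*\,d\sP(\dot\eta)\,\U.
\end{equation}

\subsection{Characterisation of the spaces}

We can now identify the Sobolev spaces of the operator \eqref{defR}.

\begin{theorem}\label{spaces}
We have $\cR\in\OP^{2,0}$ and $\cR^{-1}\in\OP^{-2,0}$. In particular $|\cR^nf|_0\sim|f|_N$. The operator
\[
Q:=(\cR^n-1)(1+L)^{-1}\in\OP^{0,0}
\]
satisfies
\begin{gather}
[Q(1+L),\G_0]=0,\label{exact}\\
|Qf|_{s+1}\lesssim|\nabla f|_s\qquad(s\in\R),\label{low}\\
|f|_{1,-1/2}\lesssim|\nabla Qf|_{0,-1/2}+|f|_{0,-1/2}.\label{Qell}
\end{gather}
\end{theorem}

\begin{proof}
By Proposition \ref{ell} and $\delta\jb\xi\le\jb{\delta\xi}\le\jb\xi$, we have $1+\G_0\in\OP^{2,-1}$ and $1+\delta^2\G_0\in\OP^{0,1}$. By \eqref{coer},
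\[
(f,(1+\G_0)f)\sim|f|_{1,-1/2}^2,\qquad(f,(1+\delta^2\G_0)f)\sim|f|_{0,1/2}^2.
\]
Multiply the first operator on both sides by $\jb D^{-1}\jb{\delta D}^{1/2}$, and the second by $\jb{\delta D}^{-1/2}$. The results are uniformly positive elements of $\OP^{0,0}$. By (P2), the inverses of the two factors of $\cR$ lie in $\OP^{-2,1}$ and $\OP^{0,-1}$. This proves the assertions on $\cR$.

Identity \eqref{exact} holds because $Q(1+L)=\cR^n-1$ is a polynomial in $\G_0$. More precisely, $\cR^n-1=A\G_0$ with
\[
A=(1+\cR+\dots+\cR^{n-1})(1+\delta^2+\delta^2\G_0)\in\OP^{N-2,1}.
\]
Hence $|Qf|_{s+1}\lesssim|\G_0(1+L)^{-1}f|_{s+N-1,1}$, and \eqref{e1} at $\eta=0$ gives \eqref{low}. Finally, $Q+(1+L)^{-1}=\cR^n(1+L)^{-1}$ has an inverse in $\OP^{0,0}$. Therefore $|f|_{1,-1/2}\lesssim|Qf|_{1,-1/2}+|f|_{0,-1/2}$, which implies \eqref{Qell}.
\end{proof}

\begin{remark}
We subtract $1$ from $\cR^n$ in order to have \eqref{low}. The $L^2$-norm of $\psi$ may grow with time, so our estimates must involve only $\nabla\psi$.
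\end{remark}

\subsection{Commutator estimates}

The commutators of $\G$ with $Q$ and with $L$ are not small. We need to know each of them up to a quadratic error, so that \eqref{exact} can cancel their main parts.

\begin{proposition}\label{commQ}
Let $A\in\OP^{0,0}$ be scalar. Then
\[
|[A,\G]f|_0\lesssim|f|_{1,-1},\qquad|[A,\G-\G_0]f|_0\lesssim|\eta|_N|f|_{1,-1}.
\]
\end{proposition}

\begin{proof}
Let $A$ act on functions on $S$ for each fixed $r$. We use \eqref{green} for $f$ with $\chi=A^*\cH g$, and for $g$ with $\chi=A\cH f$. Subtracting, we find
\[
([A,\G]f,g)=([A,\sP]\U f,\U g)+(\sP\,\U f,[\nabla_\delta,A^*]\cH g)-(\sP[\nabla_\delta,A]\cH f,\U g).
\]
Here $[\nabla_\delta,A]=([\nabla,A],0)\in\OP^{0,0}$, and likewise for $A^*$. By Proposition \ref{ell},
\[
\|\U f\|_{0,-1/2}+\|\cH f\|_{1,-1/2}\lesssim|f|_{1,-1},\qquad\|\U g\|_{-1,1/2}+\|\cH g\|_{0,1/2}\lesssim|g|_0.
\]
We apply (P3) to the first term and Lemma \ref{prod}(i) to the other two. Each term is then bounded by a constant times $\sup_r|\sP|_{W^{1,\infty}}|f|_{1,-1}|g|_0$, which proves the first inequality.

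Each term is linear in $\sP$, in the extension of $f$, and in the extension of $g$. We replace these three objects, one at a time, by their values at $\eta=0$. By \eqref{F} and Proposition \ref{ell}, each replacement costs $O(|\eta|_N|f|_{1,-1}|g|_0)$. This proves the second inequality.
\end{proof}

The next statement refines the linearisation formula of \cite[Chapter 4]{Lbook} by extracting the linear contribution of the bottom from the remainder.

\begin{proposition}\label{commL}
For $\psi\in H^N$ we have
\begin{equation}\label{lin}
L\G\psi=\G(L\psi-\delta WL\eta)-\dv(VL\eta)+[L,\G_0]\psi+R,
\end{equation}
where $|[L,\G_0]\psi|_0\lesssim|\nabla\psi|_{N,-1}$ and $|R|_0\lesssim|\eta|_N|\nabla\psi|_{N,-1}$.
\end{proposition}

\begin{proof}
For fixed $\delta$, the explicit terms of \eqref{lin} are continuous in $(\eta,\psi)\in H^N\times H^N$ with values in $H^{-2}$. We may therefore assume that $\eta$ and $\psi$ lie in every Sobolev space.

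Since $L$ commutes with $\nabla_\delta$, the identity in the previous proof gives $[L,\G]=\U^*[L,\sP]\U$. Also $d\sP(L\eta)=\sF_\kappa L\kappa$. By \eqref{dG},
\begin{equation}\label{split}
[L,\G]\psi-d\G(L\eta)\psi=\U^*[L,\sP_0]\U\psi+\U^*\mathsf C\,\U\psi,
\end{equation}
where, by the chain rule,
\[
\mathsf CY=[L;\sF,Y]+\sum_j\big(L_j\sF_{x_j}+[L_j,\sF_\kappa]\partial_j\kappa\big)Y.
\]
When we expand by the Leibniz rule, each product contains at most $N$ derivatives in total, and at most $N-1$ fall on any one factor. Remark \ref{leib} and \eqref{F} give
\[
\|\mathsf CY\|_{1,-1/2}\lesssim|\eta|_N\|Y\|_\Y,\qquad\|[L,\sP_0]Y\|_{1,-1/2}\lesssim\|Y\|_\Y.
\]
The adjoint of \eqref{e1} at $(s,\tau)=(-1,1/2)$ gives
\[
|\U^*X|_0\lesssim\|X\|_{1,-1/2},\qquad|(\U-\U_0)^*X|_0\lesssim|\eta|_N\|X\|_{1,-1/2}.
\]
Now we use \eqref{e3} for $\U$ and for $\U-\U_0$. The right-hand side of \eqref{split} equals $\U_0^*[L,\sP_0]\U_0\psi=[L,\G_0]\psi$ plus a remainder $R$, and both terms obey the stated bounds. Formula \eqref{shape} turns \eqref{split} into \eqref{lin}.
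\end{proof}

\section{Water waves over large topography}\label{S4}

\subsection{Main results}

We measure the size of a wave by
\[
\cN=\cN(\eta,\psi):=|\eta|_N+|(V,W)|_{N,-1/2}.
\]
For fixed $\delta$, this is the regularity of Theorem \ref{local}. Formally, for $\delta=0$, it is the $H^N$-norm of $(\eta,\nabla\psi)$.

\begin{theorem}\label{main}
Let $d\ge1$, let $N>d+6$ be even, and let $h$ satisfy \eqref{bottom}. There are constants $\eps_0,c,C>0$, depending only on $d$, $N$ and $h$, with the following property. Let $\delta\in(0,1]$ and $\eps\in(0,\eps_0]$, and let $(\eta_0,\psi_0)\in H^N\times H^N$ satisfy $\cN(\eta_0,\psi_0)\le\eps$. Then the solution of \eqref{WW} given by Theorem \ref{local} exists for $|t|\le c/\eps$, and
\[
\sup_{|t|\le c/\eps}\cN(\eta(t),\psi(t))\le C\eps.
\]
\end{theorem}

\begin{remark}\label{data}
By \eqref{VW} and by \eqref{e3} with $N+2$ in place of $N$, we have $\cN(\eta_0,\psi_0)\lesssim|\eta_0|_{N+2}+|\nabla\psi_0|_{N+2}$ when the right-hand side is small. So the theorem applies to $\eps$ times any fixed smooth data, for all $\delta$ at once. For amplitudes bounded away from zero, the time $1/\eps$ is of order one. That range is covered by \cite{AL,Lbook} under the usual conditions of positive depth and positive Taylor coefficient.
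\end{remark}

\begin{corollary}\label{SV}
After changing $\eps_0,c,C$, the following holds. Let $\eta_0,\psi_0\in H^{N+3}$ satisfy $|\eta_0|_{N+2}+|\nabla\psi_0|_{N+2}\le\eps\le\eps_0$, and let $(\eta^\delta,\psi^\delta)$ solve \eqref{WW} with these data. Then the Saint-Venant equations
\begin{equation}\label{SVeq}
\partial_t\eta+\dv((h+\eta)u)=0,\qquad\partial_tu+u\cdot\nabla u+\nabla\eta=0
\end{equation}
have a classical solution $(\eta^0,u^0)$ with data $(\eta_0,\nabla\psi_0)$ for $|t|\le c/\eps$, and on this interval
\[
|(\eta^\delta-\eta^0,\nabla\psi^\delta-u^0)(t)|_0\le C\eps\,\delta^2|t|.
\]
\end{corollary}

The existence statement for \eqref{SVeq} is known from \cite{BM}; the comparison is the new part.

\begin{remark}
The time scale in Theorem \ref{main} cannot be improved in general. Take $d=1$ and $h=1$. The simple waves $u=2(\sqrt{1+\eta}-1)$ of \eqref{SVeq} satisfy $\partial_tu+(1+\frac32u)\partial_xu=0$. If $u(0)=\eps\varphi'$ with $0\ne\varphi\in C_c^\infty$, then $\partial_xu$ blows up at a time $C_\varphi/\eps$. A bound $\cN\lesssim\eps$ beyond that time, uniform in $\delta$, would give a $C^1$ solution there by the proof of Corollary \ref{SV}.
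\end{remark}

\subsection{Energy estimates uniform in the parameters}

In this Subsection $(\eta,\psi)$ is a solution as in Theorem \ref{local}, on an interval containing $0$ on which $\cN\le\eps_*$. We decrease $\eps_*$ when necessary. We first estimate the coefficients.

\begin{lemma}\label{coef}
We have
\begin{gather}
|\nabla\psi|_{N,-1}\lesssim|V|_{N,-1/2}+\cN^2,\label{psi}\\
|\partial_t\eta|_{N-1}+\sup_r|\partial_t\sP|_{N-2}+|a-1|_{N-1,-1/2}+|\partial_ta|_{L^\infty}\lesssim\cN.\label{abound}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{VW} and \eqref{trade},
\begin{equation}\label{psiV}
|\nabla\psi-V|_{N,-1}\le|W\nabla\eta|_{N-1}\lesssim\cN^2,
\end{equation}
which gives \eqref{psi}. The bound on $\partial_t\eta=\G\psi$ follows from \eqref{e3}, and it implies the bound on $\partial_t\sP=\sF_\kappa\partial_t\kappa$.

Since $H^{N,-1/2}$ is an algebra, $|q|_{N,-1/2}\lesssim\cN$. By \eqref{trade} and \eqref{e1} at $(s,\tau)=(N-1,0)$,
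\[
\delta|\G q|_{N-1,-1/2}\le|\G q|_{N-2,1/2}\lesssim\cN.
\]
We can now solve \eqref{aform} for $a-1$ in the algebra $H^{N-1,-1/2}$, which gives the bound on $a-1$.

By \eqref{ident} and \eqref{Wt}, the time derivatives of $V$, $W$, $\G\psi$ and $q$ are $O(\cN)$ in $H^{N-2}$. By \eqref{dG} and \eqref{e1},
\[
\partial_t(\G q)=\G\partial_tq+\U^*(\partial_t\sP)\U q
\]
is $O(\cN)$ in $H^{N-4}$. Differentiating \eqref{aform} gives $|\partial_ta|_{N-4}\lesssim\cN$. This suffices because $N-4>d/2$.
\end{proof}

The good unknown which replaces $L\psi$ is
\[
\psi_*:=\sum_j\big(L_jV_j+\delta\,\partial_j\eta\,L_jW\big).
\]
By Lemma \ref{prod},
\begin{equation}\label{star}
\Big|\psi_*-\sum_jL_jV_j\Big|_{1,-1/2}\lesssim\cN^2,\qquad|\psi_*|_{1,-1/2}\lesssim\cN.
\end{equation}

\begin{lemma}\label{quasi}
We have $|L\psi-\psi_*|_{1,-1}\lesssim\cN^2$, and
\begin{align}
\big|D_tL\eta-\G\psi_*-[L,\G_0]\psi\big|_0&\lesssim\cN^2,\label{q1}\\
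|D_t\psi_*+aL\eta|_{1,-1/2}&\lesssim\cN^2.\label{q2}
\end{align}
\end{lemma}

\begin{proof}
Apply $L_j$ to $\partial_j\psi=V_j+\delta W\partial_j\eta$ and sum over $j$. This gives
\[
L\psi=\psi_*+\delta WL\eta+\delta\rho,\qquad\rho:=\sum_j[L_j;W,\partial_j\eta].
\]
The terms of $\rho$ are products $\partial^\gamma W\partial^{\gamma'}\eta$ with $|\gamma|+|\gamma'|=N$ and $1\le|\gamma|\le N-2$. Since $|W|_{N-1}\le\cN$, we have $|\rho|_1\lesssim\cN^2$. By \eqref{trade},
\[
|\delta\rho|_{2,-1}+|\delta WL\eta|_{1,-1}\le|\rho|_1+|WL\eta|_0\lesssim\cN^2.
\]
This proves the first assertion. By \eqref{e1} at $(s,\tau)=(1,-1/2)$, it also gives $|\G(\delta\rho)|_0\lesssim\cN^2$. Now \eqref{q1} follows from Proposition \ref{commL}, because $\partial_tL\eta=L\G\psi$ and $|(\dv V)L\eta|_0\lesssim\cN^2$.

For \eqref{q2}, apply $L_j$ to the identities $D_tV_j=-a\partial_j\eta$ and $\delta D_tW=a-1$. The terms containing $L_ja$ cancel, and we obtain
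\begin{multline*}
D_t\psi_*+aL\eta=\sum_j\Big(-[L_j,V]\cdot\nabla V_j-\delta\,\partial_j\eta\,[L_j,V]\cdot\nabla W\\
+\delta(D_t\partial_j\eta)L_jW-[L_j;a,\partial_j\eta]\Big).
\end{multline*}
The commutators are sums of products of two factors with $N$ derivatives in total and at least one on each. At most $N-1$ derivatives fall on $V$, $W$ or $\eta$, and at most $N-2$ on $a$. By \eqref{abound}, each such factor is $O(\cN)$ in $H^{1,-1/2}$, as is $L_jW$. Moreover $\partial_j\eta$ and $D_t\partial_j\eta$ are $O(\cN)$ in $W^{1,\infty}$. Remark \ref{leib} now gives \eqref{q2}.
\end{proof}

The term $[L,\G_0]\psi$ in \eqref{q1} is linear in the solution, and it is what limits the classical existence time. To remove it, we use the operator $Q$ of Theorem \ref{spaces} and set
\[
Z:=Q(L\eta+\eta)=(\cR^n-1)\eta,\qquad\Psi:=Q(\psi_*+\psi).
\]
By \eqref{low}, \eqref{psi} and \eqref{star},
\begin{equation}\label{ZP}
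|Q\psi|_2+|Z|_0+|\Psi|_{1,-1/2}\lesssim\cN.
\end{equation}

\begin{proposition}\label{system}
We have
\begin{equation}\label{sys}
D_tZ-\G\Psi=R_1,\qquad D_t\Psi+aZ=R_2,\qquad|R_1|_0+|R_2|_{1,-1/2}\lesssim\cN^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $\equiv$ denote equality up to $O(\cN^2)$ in $L^2$. By Proposition \ref{ell} we have $D_t\eta\equiv\G_0\psi$. Hence \eqref{QV} and \eqref{q1} give
\[
D_tZ\equiv Q\G\psi_*+Q[L,\G_0]\psi+Q\G_0\psi.
\]
By Proposition \ref{commQ} and the first assertion of Lemma \ref{quasi},
\[
[Q,\G]\psi_*\equiv[Q,\G_0]\psi_*\equiv[Q,\G_0]L\psi.
\]
By Proposition \ref{ell} and \eqref{ZP}, we also have $\G Q\psi_*=\G\Psi-\G Q\psi\equiv\G\Psi-\G_0Q\psi$. Therefore
\[
D_tZ-\G\Psi\equiv[Q,\G_0]L\psi+Q[L,\G_0]\psi+[Q,\G_0]\psi=[Q(1+L),\G_0]\psi.
\]
The last expression vanishes by \eqref{exact}, which proves the bound on $R_1$.

For the second equation we write
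\begin{align*}
R_2={}&Q(D_t\psi_*+aL\eta)-[Q,V\cdot\nabla]\psi_*-[Q,a-1]L\eta\\
&+Q(\partial_t\psi+\eta)+V\cdot\nabla Q\psi+(a-1)Q\eta.
\end{align*}
The first line is $O(\cN^2)$ in $H^{1,-1/2}$ by \eqref{q2}, \eqref{QV} and (P3). By \eqref{ident}, we have $\partial_t\psi+\eta=\delta W\partial_t\eta-\frac12(|V|^2+W^2)$. So the second line is $O(\cN^2)$ in $H^1$, by \eqref{abound} and \eqref{ZP}.
\end{proof}

The system \eqref{sys} has the symmetriser $\mathrm{diag}(a,\G)$. Adding the conserved quantity, we define the energy
\[
\En:=|\eta|_0^2+(\psi,\G\psi)+(aZ,Z)+(\Psi,\G\Psi).
\]

\begin{proposition}\label{energy}
We have $\En\sim\cN^2$ and
\[
|\En(t)-\En(0)|\lesssim\Big|\int_0^t\cN(t')^3\,dt'\Big|.
\]
\end{proposition}

\begin{proof}
\emph{Equivalence.} By \eqref{abound} we may assume $\frac12\le a\le2$. Then \eqref{coer} gives
\[
\En^{1/2}\sim|\eta|_0+|Z|_0+|\nabla\psi|_{0,-1/2}+|\nabla\Psi|_{0,-1/2},
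\]
so $\En^{1/2}\lesssim\cN$ by \eqref{ZP}. For the converse we treat $\eta$, $V$ and $W$ in turn. Theorem \ref{spaces} gives $|\eta|_N\sim|Z+\eta|_0\lesssim\En^{1/2}$.

Next we apply \eqref{Qell} to $\psi_*$, using $Q\psi_*=\Psi-Q\psi$. By \eqref{low}, \eqref{psiV} and \eqref{star},
\[
|\psi_*|_{1,-1/2}\lesssim|\nabla\Psi|_{0,-1/2}+|\nabla\psi|_0+|\psi_*|_{0,-1/2}\lesssim\En^{1/2}+|V|_{N-1,-1/2}+\cN^2.
\]
By \eqref{star}, the same bound holds for $\sum_jL_jV_j=-(-\Delta)^{n-1}\dv V$. The curl of $V$ is
\[
\partial_iV_j-\partial_jV_i=\delta(\partial_jW\partial_i\eta-\partial_iW\partial_j\eta),
\]
which is $O(\cN^2)$ in $H^{N-1,-1/2}$. Plancherel's theorem therefore gives
\[
|V|_{N,-1/2}\lesssim\En^{1/2}+|V|_{N-1,-1/2}+\cN^2.
\]
We interpolate the middle term between $|V|_{N,-1/2}$ and $|V|_{0,-1/2}$, and the latter is $O(\En^{1/2}+\cN^2)$ by \eqref{psiV}. With \eqref{psi} and \eqref{star}, we conclude that
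\begin{equation}\label{Vb}
|V|_{N,-1/2}+|\psi_*|_{1,-1/2}+|\nabla\psi|_{N,-1}\lesssim\En^{1/2}+\cN^2.
\end{equation}

Finally, $W=\delta D_t\eta$ gives $|W|_0\lesssim|\nabla\psi|_{N,-1}+\cN^2$ and
\[
LW=\delta D_tL\eta+\delta[L,V]\cdot\nabla\eta.
\]
The commutator is $O(\cN^2)$ in $H^{0,-1/2}$ by Remark \ref{leib}. By \eqref{trade} and \eqref{e1},
\[
\delta|\G\psi_*|_{0,-1/2}\le|\G\psi_*|_{-1,1/2}\lesssim|\psi_*|_{1,-1/2}.
\]
Thus \eqref{q1}, Proposition \ref{commL} and \eqref{Vb} give $|W|_{N,-1/2}\lesssim\En^{1/2}+\cN^2$. Altogether $\cN\lesssim\En^{1/2}+\cN^2$, and the last term is absorbed when $\eps_*$ is small.

\smallskip
\emph{Growth.} The sum of the first two terms of $\En$ is constant. Suppose for the moment that $Z$ and $\Psi$ have two more derivatives. Then \eqref{sys} and \eqref{dG} give
\begin{multline*}
\frac{d\En}{dt}=\big((\partial_ta+\dv(aV))Z,Z\big)+\big((\partial_t\sP)\U\Psi,\U\Psi\big)\\
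-2(V\cdot\nabla\Psi,\G\Psi)+2(aZ,R_1)+2(R_2,\G\Psi).
\end{multline*}
All the terms except the third are $O(\cN^3)$, by \eqref{e1} at $s=\tau=0$, \eqref{abound}, \eqref{ZP} and \eqref{sys}. For the third we use \eqref{green} with $\chi=V\cdot\nabla\cH\Psi$. Since $V$ does not depend on $r$, integration by parts in $x$ gives
\[
(V\cdot\nabla\Psi,\G\Psi)=\sum_k\Big(\big(\sP\,\U\Psi,(\nabla V_k,0)\,\partial_k\cH\Psi\big)-\tfrac12\big(\partial_k(V_k\sP)\,\U\Psi,\U\Psi\big)\Big).
\]
This is $O(|V|_{W^{1,\infty}}\|\U\Psi\|_0^2)=O(\cN^3)$.

To remove the extra regularity, fix $\delta$ and apply the computation to $(M_\nu Z,M_\nu\Psi)$, where $M_\nu=(1-\nu\Delta)^{-1}$ and $0<\nu\le1$. This pair solves \eqref{sys} with right-hand sides $M_\nu R_1$, $M_\nu R_2$, plus the commutators of $M_\nu$ with $V\cdot\nabla$, $\G$ and $a$ applied to $Z$ or $\Psi$. The family $M_\nu$ is bounded in $\OP^{0,0}$. By \eqref{QV}, Proposition \ref{commQ} and (P3), these commutators define uniformly bounded operators on $L^2\times H^{1,-1/2}$. As $\nu\to0$ they tend to zero on smooth functions, and hence strongly. We integrate in time and pass to the limit by dominated convergence.
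\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
The bound on $a-1$ in Lemma \ref{coef} was derived from the fixed-time formula \eqref{aform}, so it applies to the data. Thus $\cN\le\eps_*$ implies $a\ge\frac12$ and $h+\eta\ge\frac12\inf h$, and Theorem \ref{local} provides a maximal solution. Along it $\cN$ is continuous.

By Proposition \ref{energy} there is $C_1\ge1$, independent of $\delta$, such that
\[
\cN(t)^2\le C_1\Big(\eps^2+t\sup_{[0,t]}\cN^3\Big)
\]
as long as $\cN\le\eps_*$ on $[0,t]$. Set $C=2\sqrt{C_1}$, $\eps_0=\eps_*/C$ and $c=C^{-3}$. If $\cN\le C\eps$ on $[0,t]$ and $t\le c/\eps$, then $\cN(t)^2\le2C_1\eps^2<C^2\eps^2$. By continuity, $\cN\le C\eps$ on the part of $[0,c/\eps]$ where the solution exists.

There we also have $|\partial_t\psi|_0\lesssim\eps$ by \eqref{ident}. For fixed $\delta$, all the norms in Theorem \ref{local} are bounded in terms of $\cN$ and $|\psi|_0$, by \eqref{psi}. The depth and the Taylor coefficient stay bounded below. Hence the solution can be continued to the whole of $[0,c/\eps]$. Negative times follow from the symmetry $(t,\psi)\mapsto(-t,-\psi)$.
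\end{proof}

\begin{proof}[Proof of Corollary \ref{SV}]
By Remark \ref{data} and Theorem \ref{main}, we have $\cN\lesssim\eps$ for $|t|\le c/\eps$. We first show that $(\eta,u):=(\eta^\delta,\nabla\psi^\delta)$ solves \eqref{SVeq} up to $O(\eps\delta^2)$ in $L^2$.

Let $\Phi=\cH\psi$ and $J=\sP\,\U\psi$, so that $\|J\|_\Y\lesssim\eps$. By \eqref{green}, $J_{d+1}$ vanishes at $r=-1$ and $\partial_rJ_{d+1}=-\delta\dv J'$. Hence $\sup_r|J_{d+1}|_{N-2}\lesssim\eps\delta$. The last row of $\sP$ gives
\[
\partial_r\Phi=\frac{\delta\,\partial_r\Sigma}{1+\delta^2|\nabla\Sigma|^2}\big(J_{d+1}+\delta\nabla\Sigma\cdot\nabla\Phi\big),
\]
so $\partial_r\Phi$ and $\Phi-\psi$ are $O(\eps\delta^2)$ in $H^{N-2}$, uniformly in $r$. Taking $\chi$ independent of $r$ in \eqref{green}, we find
\[
\G\psi=-\dv\int_{-1}^0(\partial_r\Sigma\,\nabla\Phi-\nabla\Sigma\,\partial_r\Phi)\,dr=-\dv((h+\eta)u)+O(\eps\delta^2).
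\]
The residual in the second equation of \eqref{SVeq} is $\frac12\nabla\big((1+\delta^2|\nabla\eta|^2)W^2\big)$. It is $O(\eps^2\delta^2)$, because $|W|_{N-1}\lesssim\eps\delta$ by \eqref{VW}.

Now let $(\eta',u')$ correspond to a parameter $\delta'\le\delta$, and put $(\tilde\eta,\tilde u)=(\eta-\eta',u-u')$. Up to $O(\eps\delta^2)$ in $L^2$,
\[
\partial_t\tilde\eta+\dv((h+\eta)\tilde u)+\dv(\tilde\eta u')=0,\qquad\partial_t\tilde u+\nabla\tilde\eta+u'\cdot\nabla\tilde u+\tilde u\cdot\nabla u=0.
\]
Let $e^2=\int(\tilde\eta^2+(h+\eta)|\tilde u|^2)\,dx$. In its time derivative, the contributions of $\dv((h+\eta)\tilde u)$ and $\nabla\tilde\eta$ cancel. After integration by parts, the remaining quadratic terms have coefficients $O(\eps)$. Thus $|(e^2)'|\lesssim\eps e^2+\eps\delta^2e$, and Gr\"onwall's lemma gives $e(t)\lesssim\eps\delta^2|t|$ for $|t|\le c/\eps$.

The family is therefore Cauchy in $L^2$ as $\delta\to0$, uniformly in time, and it is bounded in $H^{N-1}$. By interpolation it converges in $H^{N-2}$, so its limit is a classical solution of \eqref{SVeq}. Letting $\delta'\to0$ gives the estimate.
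\end{proof}

\section{Conclusion and future work}\label{S5}

A smooth bottom of any size is compatible with the existence time $1/\eps$, uniformly in the shallowness parameter. It affects the constants which compare the spaces of $\cR$ with the usual Sobolev spaces, but it produces no linear growth rate in the energy.

\medskip
\noindent\textbf{Future work}\\
The following cases are not covered by our argument.
\begin{itemize}
\item Flows with vorticity or variable density. One would have to combine the energy $\En$ with transport estimates inside the fluid.
\item Depths which vanish at a shoreline. There $\sP_0$ degenerates and the proof of Theorem \ref{spaces} fails.
\item Lower regularity. The condition $N>d+6$ keeps the product estimates elementary, and we do not expect it to be optimal.
\item The Green--Naghdi equations. Their counterpart of $\G_0$ is bounded for fixed $\delta$, so no polynomial in it is elliptic of positive order.
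\end{itemize}

\end{document}
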